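# The relative Fontaine–Mazur conjecture for rank two local systems with a cusp over totally real fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be a geometrically irreducible rank two $\ell$-adic local system on a curve over a totally real field, with infinite monodromy at a rational cusp. We prove that, up to twist, $L$ comes from an abelian scheme. Nothing is assumed about $\ell$, the residual representation, rigidity or Frobenius traces. The main step is an unconditional proof that the Frobenius traces generate a number field.

## 1. Introduction

The relative Fontaine–Mazur conjecture [LZ], in Petrov's form [Pe], predicts that a geometrically irreducible $\overline{\mathbb Q}_\ell$-local system on a smooth variety over a number field is, over $\overline{\mathbb Q}$, of geometric origin. Geometric origin is known for rigid local systems on punctured lines [Ka] and for rigid local systems of rank two [CS]. Without rigidity, the best result on curves was the following.

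**Theorem 1.1** (Krishnamoorthy–Yang–Zuo [KYZ, Theorem 1.4]). *Let $T$ be a geometrically irreducible rank two local system with cyclotomic determinant on a smooth geometrically connected curve $C$ over a number field, with infinite local monodromy at some cusp. Suppose that $T$ extends to an integral model on which all Frobenius traces lie in one number field. Then $T$ is a summand of the $\overline{\mathbb Q}_\ell$-Tate module of an abelian scheme over $C$.*

The case of rational traces is due to Snowden–Tsimerman [ST]. Krishnamoorthy–Lam [KL] treat rank three when the traces lie in a totally real number field. All these results *assume* that the trace field is a number field, and [KYZ, Remark 1.5] identifies this as the remaining obstacle. Shimizu [Sh] proved finiteness of trace fields assuming conjectures on Galois representations together with the Generalized Riemann Hypothesis.

We remove the assumption over totally real fields. From now on $K$ is a totally real number field, $U/K$ is a smooth geometrically connected curve, and $\ell$ is any prime. Call a homomorphism from $\pi_1(U)$ to $\mathrm{GL}_2$ or $\mathrm{PGL}_2$ *odd* if, for each real place $v$, complex conjugation at some point of $U(K_v)$ has nontrivial image in $\mathrm{PGL}_2$.

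**Theorem A.** *Let $L$ be a geometrically irreducible rank two $\overline{\mathbb Q}_\ell$-local system on $U$ with infinite local monodromy at some cusp. Assume that this cusp is $K$-rational or, more generally, that $L$ is odd. Then there are a character $\psi$ of $G_K$ and an abelian scheme $g\colon A\to U$ such that $L\otimes\psi$ is a direct summand of $R^1g_*\overline{\mathbb Q}_\ell$. If $\det L$ is $\overline{\mathbb Q}_\ell(-1)$ up to a character of finite order, one can take $\psi=1$.*

**Theorem B.** *Let $P$ be a $K$-rational cusp of $U$.*

1. *Let $L$ be a geometrically irreducible, geometrically self-dual rank three local system on $U$, with trivial determinant and infinite monodromy at $P$. Then $L$ is a summand of $R^2g_*\overline{\mathbb Q}_\ell(1)$ for an abelian scheme $g\colon A\to U$.*
2. *Let $L$ be an irreducible rank two local system on $U_{\overline K}$ with infinite monodromy at $P$, whose isomorphism class is fixed by $G_K$. Then $L$ is a summand of $R^1$ of an abelian scheme over $U_{\overline K}$. In particular, the traces of all topological loops are algebraic integers.*

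Both theorems follow from a projective statement.

**Theorem C.** *Let $\bar r\colon\pi_1(U)\to \mathrm{PGL}_2(\overline{\mathbb Q}_\ell)$ be continuous and odd, with Zariski dense geometric monodromy and infinite local monodromy at some cusp. Then, over a connected finite étale cover of $U$, $\bar r$ is the projectivization of a rank two summand, with cyclotomic determinant, of the Tate module of an abelian scheme.*

We do not treat general number fields, or local systems whose local monodromies are all finite.

### Method

As in Deligne [De] and Shimizu [Sh], we show by induction on $Q$ that an automorphism $\sigma$ of $\mathbb C$ which fixes the traces above primes of norm less than $Q$ also fixes them above primes of norm $Q$, in our case up to sign. Shimizu uses the Riemann hypothesis on one horizontal curve. We use $Q^{1/7}$ horizontal curves at once. If the induction step failed, they would give too many nearly orthogonal forms $\pi\boxtimes\pi^\sigma$ on $\mathrm{GL}_4$, all biased in the same direction at small primes. This is a large sieve argument in the style of Linnik and Duke–Kowalski [DK] (§4).

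The sieve needs many points of small height whose stalks are modular over fields of controlled discriminant. Potential modularity over unspecified fields does not suffice. We construct such points in §3, using a modularity theorem proved in §2.

### Conventions

Frobenius elements are arithmetic, and $\varepsilon$ is the $\ell$-adic cyclotomic character. $E/\mathbb Q_\ell$ is finite, with ring of integers $\mathcal O$. In §§2–4 all two-dimensional representations have determinant $\varepsilon$. *Modular* means attached to a Hilbert cusp form of parallel weight two and trivial character.

Let $k/\mathbb Q_p$ be finite. Call $\rho\colon G_k\to\mathrm{GL}_2(E)$ *special* if
$$\rho\cong\chi\otimes\begin{pmatrix}\varepsilon&c\\0&1\end{pmatrix},\qquad \chi^2=1,$$
where the class of $c$ in $H^1(k,E(1))=\widehat{k^\times}\otimes E$ has nonzero valuation. For $p\ne\ell$ this means that inertia has infinite image. For $p=\ell$ it means that $\rho$ is de Rham, with the labelled Hodge–Tate weights of $1\oplus\varepsilon$, and is not potentially crystalline. In particular, the property is insensitive to finite extensions of $k$. By local–global compatibility (see [Sk] and its references), a modular representation is special at $v$ exactly when its local component is $\mathrm{St}\otimes\chi$.

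## 2. A uniform modularity theorem

**Theorem 2.1.** *Let $\mathcal G\subset\mathrm{GL}_2(\mathcal O)$ be a closed subgroup, Zariski dense in $\mathrm{GL}_2$. There is an integer $n=n(\mathcal G)\geq2$ with the following property. Let $F$ be totally real, and let $\Sigma$ be a finite set of finite places containing those above $\ell$. Let $\rho_1,\rho_2\colon G_F\to\mathrm{GL}_2(\mathcal O)$ be special at every place of $\Sigma$ and unramified at the other finite places. Suppose that $\rho_1\equiv\rho_2\pmod{\ell^n}$, and that their image modulo $\ell^n$ equals that of $\mathcal G$. If $\rho_1$ is modular, so is $\rho_2$.*

The idea of deducing modularity from a deep congruence by Hensel's lemma is due to Thorne [Th]. His constant is allowed to depend on local data, and his application is to potentially crystalline representations. We need special representations, and we must choose $\Sigma$ after $n$, so we give a full proof. It also uses Kisin's framings, and the treatment of Taylor–Wiles primes by Pan [Pa] and Newton–Thorne [NT]. For standard background see [Ge]. Notation is local to this section.

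### 2.1. The constant

The Lie algebra of $\mathcal G$ acts absolutely irreducibly on $E^2$, so it is reductive with scalar centre. The centre is nonzero because $\det\mathcal G$ is infinite. Hence $\mathcal G$ contains a scalar $\omega$ of infinite order.

The commutator subgroup of $\mathcal G$ is Zariski dense in $\mathrm{SL}_2$. Choose $\gamma_1,\gamma_2,\gamma_3$ in it, with $(\operatorname{tr}\gamma_j)^2\neq4$, such that the $w_j=\gamma_j-\gamma_j^{-1}$ span $\mathfrak{sl}_2(E)$. Choose $a\geq1$ such that $2$, $\omega^2-1$ and all $(\operatorname{tr}\gamma_j)^2-4$ divide $\ell^a$, and such that $\ell^a\mathfrak{sl}_2(\mathcal O)\subset\sum\mathcal Ow_j$. Put
$$b=7a,\qquad n=2b+1.$$

Make a totally real solvable base change, linearly disjoint from the field cut out by $\rho_1\bmod\ell^n$. By solvable descent we may then assume that $[F:\mathbb Q]$ and $|\Sigma|$ are even, and that $\rho_1\bmod\ell^n$ is trivial on $G_v:=G_{F_v}$ for $v\in\Sigma$. Both $\rho_i|_{G_v}$ are now extensions of $1$ by $\varepsilon$. Enlarge $E$ to contain the eigenvalues of all $\rho_1(g)$.

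### 2.2. Taylor–Wiles primes

Let $G$ be the Galois group of the maximal extension of $F$ unramified outside $\Sigma$ and $\infty$. Let $V=\mathfrak{sl}_2(\mathcal O)$, with the adjoint action through $\rho_1$. Put
$$V_e=V/\ell^e,\qquad V^*=\operatorname{Hom}_{\mathcal O}(V,E/\mathcal O)(1),\qquad V_e^*=V^*[\ell^e].$$
Choose $\theta\in G$ with $\rho_1(\theta)\equiv\omega\pmod{\ell^n}$. It acts on $V_n^*$ as $\omega^2$. Thus $H^0(G,V^*)$ has no element of order $\ell^{a+1}$, and so is killed by $\ell^a$.

Call $\sigma\in G$ *admissible* if $\varepsilon(\sigma)=1$ and $\rho_1(\sigma)\equiv\gamma_j\pmod{\ell^n}$ for some $j$. Each $j$ occurs, since $\gamma_j$ is a product of commutators.

**Lemma 2.2.** *A class in $H^1(G,V^*)$ which is trivial on the closed subgroup generated by each admissible element is killed by $\ell^{2a}$.*

*Proof.* It suffices to treat a class killed by $\ell^{2a+1}$. Represent it by a cocycle $c$ with values in $V_n^*$. For admissible $\sigma$, the element $c(\sigma)\in(\sigma-1)V^*$ kills the $\sigma$-fixed vector $\rho_1(\sigma)-\rho_1(\sigma)^{-1}$. It therefore kills the corresponding $w_j$.

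Let $H$ be the kernel of $(\rho_1\bmod\ell^n,\varepsilon)$. For $h\in H$, the element $h\sigma$ is admissible and $c(h\sigma)=c(h)+c(\sigma)$. Hence $c(h)$ kills all the $w_j$, and $\ell^ac(h)=0$. So $\ell^ac$ is a cocycle on $G/H$. Since $\theta$ is central in $G/H$, the class of $\ell^ac$ is killed by $\omega^2-1$. ∎

The module $H^1(G,V^*)$ is Artinian, so finitely many admissible elements $\sigma_1,\dots,\sigma_q$ suffice in Lemma 2.2. By Chebotarev, choose sets of places $Q_N=\{v_{1,N},\dots,v_{q,N}\}$, disjoint from $\Sigma$, with Frobenius elements $\phi_{i,N}\to\sigma_i$ in $G$. Their norms tend to $1$ in $\mathbb Z_\ell$, as fast as we wish.

Fix $e$ and take $N$ large. Let $\mathcal D$ be the group of classes in $H^1(F,V_e^*)$ that are unramified outside $\Sigma\cup Q_N$ and trivial at $Q_N\cup\infty$. They lie in the finite group $H^1(G,V_e^*)$, and hence are trivial on each $\sigma_i$. The kernel of $H^1(G,V^*_e)\to H^1(G,V^*)$ is a quotient of $H^0(G,V^*)$. Therefore
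$$\ell^{3a}\mathcal D=0,\qquad |\mathcal D|\text{ is bounded independently of }e.\tag{1}$$

### 2.3. A limit of Galois groups

We pass to subsequences of $N$ freely. Let $F_1$ be the field cut out by the residual representation of $\rho_1$. Let $G_N$ be the Galois group over $F$ of the maximal pro-$\ell$ extension of $F_1$ unramified outside $\Sigma\cup Q_N\cup\infty$. Define $G_0$ in the same way, with $Q_0=\emptyset$.

The kernel of $G_N\to G_0$ is normally generated by generators of tame inertia at the $v_{i,N}$. By the Frattini argument in the pro-$\ell$ subgroup, the $G_N$ have a bounded number of generators. So we can choose a finitely generated free profinite group $\Gamma$, and surjections $\Gamma\to G_N$ lifting a fixed map to $G_0$. We arrange that fixed elements $\tau_i\in\Gamma$ map to these inertia generators. Lift the $\phi_{i,N}$ to $\Gamma$, and assume $\phi_{i,N}\to\phi_i$.

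By a diagonal argument, the image of $\ker(\Gamma\to G_N)$ in each finite quotient of $\Gamma$ is eventually constant. We obtain a quotient $G_\infty$ of $\Gamma$ whose finite quotients are exactly those finite quotients of $\Gamma$ that factor through $G_N$ for all large $N$.

For $v\in\Sigma$ the group $G_v$ is topologically finitely generated, so we may also assume that the maps $G_v\to G_N$ converge to a map $G_v\to G_\infty$. Checking on finite quotients, $\phi_i$ and $\tau_i$ commute in $G_\infty$, and killing the $\tau_i$ gives $G_0$.

### 2.4. The framed deformation ring

Let $R$ be the complete Noetherian local $\mathcal O$-algebra classifying tuples $(\rho,(\alpha_v)_{v\in\Sigma})$. Here $\rho$ is a lift to $G_\infty$ of the residual representation of $\rho_1$, with determinant $\varepsilon$, and each $\alpha_v\in\mathrm{SL}_2$ is residually trivial.

Let $\xi_i\colon R\to\mathcal O$ be the point $(\rho_i,1)$, and put $I=\ker\xi_1$. Let $u_1,\dots,u_m\in I$ be the entries of the matrices $\alpha_v^{-1}\rho(g)\alpha_v-\rho_1(g)$, where $v\in\Sigma$ and $g$ runs through a finite set of topological generators of $G_v$.

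**Lemma 2.3.** *The $\mathcal O$-module $\Omega=I/(I^2,u_1,\dots,u_m)$ has rank $m'=q+3-[F:\mathbb Q]$, and its torsion is killed by $\ell^b$.*

*Proof.* The group $Z_e=\operatorname{Hom}(\Omega,\mathcal O/\ell^e)$ consists of tuples $(c,(x_v))$ with $c\in Z^1(G_\infty,V_e)$, $x_v\in V_e$ and $c|_{G_v}=\partial x_v$. For $N$ large in terms of $e$, we can compute $Z_e$ and $Z_{2e}$ using cocycles of $G_F$ unramified outside $\Sigma\cup Q_N\cup\infty$.

Let $\mathrm{Sel}$ be the group of such classes that are trivial at $\Sigma$. Its dual Selmer group is $\mathcal D$. The Greenberg–Wiles formula gives
$$
|Z_e|=\frac{|\mathrm{Sel}|\,|V_e|}{|H^0(F,V_e)|}\prod_{v\in\Sigma}|H^0(F_v,V_e)|
=\frac{|V_e|\,|\mathcal D|}{|H^0(F,V_e^*)|}\prod_{v\in Q_N}|H^0(F_v,V_e^*)|\prod_{v\mid\infty}\frac{|H^1(F_v,V_e)|}{|H^0(F_v,V_e)|}.
$$
Each $\sigma_i$ and each complex conjugation fixes exactly a line in $V\otimes E$. So $|Z_e|$ equals $|\mathcal O/\ell^e|^{m'}$ up to factors bounded independently of $e$. This gives the rank.

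For the torsion, it suffices to show that $\ell^{7a}$ kills the cokernel of $Z_{2e}\to Z_e$ for every $e$. Take $(c,(x_v))\in Z_e$. The obstruction to lifting $c$ is a global class in $H^2(V_e)$. It is trivial at $\Sigma$ and killed by $2$ at $\infty$.

At $v=v_{i,N}$, local duality identifies the image of the obstruction map with the dual of the cokernel of $H^0(F_v,V_{2e}^*)\to H^0(F_v,V_e^*)$. Let $(X-1)p(X)$ be the characteristic polynomial of $\sigma_i$ on $V$. Applying $p(\sigma_i)$ to any lift of an invariant vector gives an invariant vector. So this cokernel is killed by $p(1)=4-(\operatorname{tr}\rho_1(\sigma_i))^2$, which divides $\ell^a$.

Thus $\ell^a$ times the obstruction is everywhere locally trivial. By Poitou–Tate duality and (1), $\ell^{4a}c$ lifts to a cocycle $\tilde c$. Lift the $\ell^{4a}x_v$ to $\tilde x_v$. The cocycles $\tilde c|_{G_v}-\partial\tilde x_v$ take values in $\ell^eV_{2e}\cong V_e$. Again by Poitou–Tate, the cokernel of restriction from the global $H^1(V_e)$ to $\bigoplus_{v\in\Sigma}H^1(F_v,V_e)$ is dual to a quotient of $\mathcal D$. After multiplying by a further $\ell^{3a}$, we can therefore correct $(\tilde c,(\tilde x_v))$ to an element of $Z_{2e}$. ∎

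Choose $u_{m+1},\dots,u_{m+m'}\in I$ lifting a basis of $\Omega$ modulo torsion, and write $u=(u_1,\dots,u_{m+m'})$. Then
$$\ell^bI\subset I^2+\textstyle\sum_j\mathcal Ou_j.\tag{2}$$

**Lemma 2.4.** *For each $\varphi\in R$ there is a restricted power series $\varphi^*\in\mathcal O\langle Y_1,\dots,Y_{m+m'}\rangle$ such that $\xi(\varphi)=\varphi^*(\xi(u)/\ell^n)$. This holds for $\xi=\xi_2$, and for every $\mathcal O$-algebra map $\xi\colon R\to E[[s]]$ lifting $\xi_1$.*

*Proof.* Let $z$ be a tuple of generators of $I$. By (2), $\ell^bz=cu+h(z)$, with $c$ a matrix over $\mathcal O$ and $h$ a tuple of power series over $\mathcal O$ of order at least two. The substitution $z=\ell^{b+1}Z$, $u=\ell^{2b+1}Y$ turns this into
$$Z=cY+\ell\,\tilde h(Z),$$
with $\tilde h$ restricted and of order at least two. By contraction, this equation has a solution $Z=\Phi(Y)$ over $\mathcal O\langle Y\rangle$ with $\Phi(0)=0$. For given $Y$, the solution is unique both among tuples in $\mathcal O$ and among tuples in $sE[[s]]$. Write $\varphi$ as a power series in $z$, and substitute $z=\ell^{b+1}\Phi(Y)$. This works for $\xi_2$ because $\xi_2(I)\subset\ell^n\mathcal O$. ∎

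### 2.5. Hecke algebras

Let $\mathbf G$ be the adjoint group of the quaternion algebra over $F$ ramified exactly at $\Sigma\cup\infty$. Let $\mathcal U\subset\mathbf G(\mathbb A_F^\infty)$ be the compact open subgroup equal to $\mathbf G(F_v)$ at $v\in\Sigma$ and to $\mathrm{PGL}_2(\mathcal O_{F_v})$ elsewhere. Let $\mathcal U_{0,N}\subset\mathcal U$ have Iwahori level at $Q_N$. The ratios of the diagonal entries give a surjection $\mathcal U_{0,N}\to\Delta_N=(\mathbb Z/\ell^N)^q$, with kernel $\mathcal U_{1,N}$.

Torsion elements of $\mathbf G(F)$ have bounded order. We take the norms of the $v_{i,N}$ so close to $1$ that elements of such order die in $\Delta_N$. Then $\Delta_N$ acts freely on $\mathbf G(F)\backslash\mathbf G(\mathbb A_F^\infty)/\mathcal U_{1,N}$.

Consider the dual of the module of $\mathcal O$-valued functions on this finite set. It carries commuting operators: $T_v$ for $v\notin\Sigma\cup Q_N$, the operators $U_i$ at $v_{i,N}$ corresponding to $\phi_{i,N}$, and the diamond operators $\delta_i$ corresponding to $\tau_i$.

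By Jacquet–Langlands, $\rho_1$ gives an eigenfunction of level $\mathcal U_{0,N}$ whose $U_i$-eigenvalue $\mu_{i,N}$ is an eigenvalue of $\rho_1(\phi_{i,N})$. Assume $\mu_{i,N}\to\mu_i$. Let $M_N$ be the localization of our module at the corresponding maximal ideal. It is free over $\mathcal O[\Delta_N]$, and the eigenfunction, suitably scaled, defines a surjective eigenfunctional $\bar\lambda_N\colon M_N\to\mathcal O$.

Let $R^{\rm ps}$ be the universal deformation ring, with determinant $\varepsilon$, of the residual pseudorepresentation of $\rho_1$ on $\Gamma$, in the sense of [Ch]. It is Noetherian and topologically generated by the traces $t(\gamma)$. It acts on $M_N$ through the algebra of the $T_v$, where $t$ factors through $G_N$. Local–global compatibility gives the following identities on $M_N$:
$$t\big((g-\varepsilon(g))(h-1)\gamma\big)=0\qquad(v\in\Sigma;\ g,h\in G_v;\ \gamma\in G_N),\tag{3}$$
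$$t(\phi_{i,N}^j\tau_i^k)=U_i^j\delta_i^k+\varepsilon(\phi_{i,N})^jU_i^{-j}\delta_i^{-k}\qquad(j,k\in\{0,1\}).\tag{4}$$
These hold also for the one-dimensional automorphic representations, whose traces are $\chi+\chi\varepsilon$.

Put $\Lambda=\mathcal O[[y_1,\dots,y_q]]$ and $P=\Lambda[[X_1,\dots,X_r]]$. Let $y_i$ act on $M_N$ as $\delta_i-1$, and let $X_i$ act as $U_i-\mu_{i,N}$ for $i\le q$. Let the remaining $X_j$ act through fixed generators of the kernel of the point $\rho_1$ of $R^{\rm ps}$. Put $\mathfrak p_1=(X,y)$. Then $\bar\lambda_N$ kills $\mathfrak p_1M_N$, so the annihilator $\mathfrak I_N$ of $M_N$ lies in $\mathfrak p_1$.

For ideals of $P$, write $\mathfrak J_N\to\mathfrak J$ if, for each $k$, we have $\mathfrak J_N+\mathfrak m_P^k=\mathfrak J+\mathfrak m_P^k$ for large $N$. Every sequence of ideals has a convergent subsequence. Elements of $\mathfrak J$ are limits of elements of the $\mathfrak J_N$. Sums, products and inclusions pass to the limit.

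Let $\mathfrak I=\lim\mathfrak I_N$ and $\mathbb T=P/\mathfrak I$. This is an $R^{\rm ps}$-algebra in which $t$ factors through $G_\infty$. The identities (3) and (4) persist, with $\phi_i$ in place of $\phi_{i,N}$, $U_i=\mu_i+X_i$ and $\delta_i=1+y_i$. By (4), $\mathbb T$ is finite over $R^{\rm ps}$.

Let $A$ be the completion of $\mathbb T_{\mathfrak p_1}$. As $\rho_1\otimes E$ is absolutely irreducible, $t$ is the trace of a lift $\rho_A\colon G_\infty\to\mathrm{GL}_2(A)$ of $\rho_1$, whose image spans $M_2(A)$. By (3), $(\rho_A(g)-\varepsilon(g))(\rho_A(h)-1)=0$ for $g,h\in G_v$. Taking $h$ with $\varepsilon(h)\neq1$ shows that $\rho_A|_{G_v}$ is an extension of $1$ by $\varepsilon$.

**Lemma 2.5.** *A tangent vector of $A$ is zero if* (i) *$t$ is constant along it, or if* (ii) *it kills all the $y_i$.*

*Proof.* (i) We have $\mu_i\neq\mu_i^{-1}$. So (4) determines first $U_i$, and then $\delta_i$, in terms of $t$.

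(ii) Let $\rho$ be the corresponding first-order deformation. The matrix $\rho(\tau_i)$ commutes with $\rho(\phi_i)$, which has distinct eigenvalues. By (4), $t(\tau_i)=2$ and $t(\phi_i\tau_i)=t(\phi_i)$, so $\rho(\tau_i)=1$. Thus $\rho$ is a representation of $G_0$, and it is semistable above $\ell$. Steinberg representations are generic, so $H^1_g=H^1_f$ at each place of $\Sigma$ [NT, §1]. The class of $\rho$ therefore lies in $H^1_f(F,\operatorname{ad}\rho_1\otimes E)$. This group vanishes for every non-CM Hilbert modular form and every $\ell$ [NT, Theorem B]. Now apply (i). ∎

### 2.6. A finitely generated patched module

The ranks of the $M_N$ over $\mathcal O[\Delta_N]$ need not be bounded. We replace the $M_N$ by quotients constructed from a Bézoutian.

**Lemma 2.6.** *The ring $A$ is regular of dimension $q$. There is a finitely generated $\mathbb T$-module $\mathcal M$ with $\mathcal M_{\mathfrak p_1}\cong\mathbb T_{\mathfrak p_1}$ and with the following property: if $h_N\to h$ in $P$ and $h_NM_N\subset(y)M_N$ for all $N$, then $h\mathcal M\subset(y)\mathcal M$.*

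*Proof.* By Lemma 2.5(ii), there are $f_1,\dots,f_r\in\mathfrak I$ such that $J=\det(\partial f_i/\partial X_j)(0)\neq0$. Choose $f_{i,N}\in\mathfrak I_N$ tending to $f_i$, with Jacobians $J_N\to J$. In $\Lambda[[X,X']]$ write
$$f_{i,N}(X)-f_{i,N}(X')=\sum_jb_{ij}(X_j-X_j'),\qquad B_N=\det(b_{ij}).$$

By freeness, $\bar\lambda_N$ lifts to a $\Lambda$-linear map $\lambda_N\colon M_N\to\mathcal O[\Delta_N]$. For $x\in M_N$ and $\Psi=\sum_\nu X^\nu\Psi_\nu(X')$, put
$$\langle\Psi,x\rangle=\sum_\nu\lambda_N(\Psi_\nu x)X^\nu\in\mathcal O[\Delta_N][[X]].$$
For $h\in P$ we have $\langle h(X)\Psi,x\rangle=h\langle\Psi,x\rangle$ and $\langle h(X')\Psi,x\rangle=\langle\Psi,hx\rangle$. By Cramer's rule, $(h(X)-h(X'))B_N$ lies in the ideal generated by the $f_{i,N}(X)-f_{i,N}(X')$. Since the $f_{i,N}$ kill $M_N$, the formula $x\mapsto\langle B_N,x\rangle$ defines a $P$-linear map
$$M_N\to P/\mathfrak c_N,\qquad \mathfrak c_N=\big(f_{1,N},\dots,f_{r,N},\ (1+y_1)^{\ell^N}-1,\dots,(1+y_q)^{\ell^N}-1\big).$$
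Modulo $\mathfrak p_1$ this map is $J_N\bar\lambda_N$.

Write its image as $\mathfrak b_N/\mathfrak c_N$. Let $\mathfrak b=\lim\mathfrak b_N$, and note that $\mathfrak c_N\to\mathfrak c=(f_1,\dots,f_r)$. Then
$$\mathfrak I\mathfrak b\subset\mathfrak c\subset\mathfrak I,\qquad \mathfrak b\not\subset\mathfrak p_1.$$
Hence $\mathbb T_{\mathfrak p_1}=(P/\mathfrak c)_{\mathfrak p_1}$, which is regular of dimension $q$. Take $\mathcal M=\mathfrak b/\mathfrak c$. The last assertion is the limit of the inclusions $h_N\mathfrak b_N\subset(y)\mathfrak b_N+\mathfrak c_N$. ∎

### 2.7. A path from $\rho_1$ to $\rho_2$

**Lemma 2.7.** *If $\varphi\in R^{\rm ps}$ maps to zero in $A$, then $\varphi(\rho_2)=0$.*

*Proof.* Adjoin to $A$ universal elements $\beta$ and $\alpha_v$ ($v\in\Sigma$) of the formal group of $\mathrm{SL}_2$. This gives a regular ring $A'$ of dimension $q+3+3|\Sigma|$. The tuple $(\beta\rho_A\beta^{-1},(\alpha_v))$ defines a map $R\to A'$.

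Let $A_v$ classify the lifts of $\rho_1|_{G_v}$ to Artinian local $E$-algebras that are extensions of $1$ by $\varepsilon$. Such a lift is given by a line and a cocycle. So $A_v$ is formally smooth of dimension $1+\dim Z^1(G_v,E(1))$. This is $3$ if $v\nmid\ell$, and $3+[F_v:\mathbb Q_\ell]$ if $v\mid\ell$.

The local representations $\alpha_v^{-1}\beta\rho_A\beta^{-1}\alpha_v$ and the elements $u_{m+j}$ define a map
$$\Big(\widehat{\bigotimes}_{v\in\Sigma}A_v\Big)[[x_1,\dots,x_{m'}]]\longrightarrow A'.\tag{5}$$
Both rings are regular, and they have the same dimension by Lemma 2.3. A tangent vector of $A'$ that vanishes on the source kills $u$. By (2) it vanishes on $R$. By Lemma 2.5(i) it vanishes on $A$, and by Schur's lemma it vanishes on $\beta$. So (5) is surjective, hence an isomorphism.

For $v\in\Sigma$ and $i=1,2$, write
$$\rho_i|_{G_v}=h_i\begin{pmatrix}\varepsilon&c_i\\0&1\end{pmatrix}h_i^{-1},\qquad h_i\in\mathrm{SL}_2(\mathcal O).$$
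On $G_v$ we have $c_i\equiv0$ and $\varepsilon\equiv1\pmod{\ell^n}$. Using elementary matrices, choose $h(s)\in\mathrm{SL}_2(\mathcal O[s])$ with $h(0)=h_1$ and $h(1)=h_2$. Then
$$h(s)\begin{pmatrix}\varepsilon&(1-s)c_1+sc_2\\0&1\end{pmatrix}h(s)^{-1}$$
is a polynomial family of representations of $G_v$, trivial modulo $\ell^n$, joining $\rho_1|_{G_v}$ to $\rho_2|_{G_v}$.

These families, together with $x_j\mapsto s\,\xi_2(u_{m+j})$, define through (5) a map $\xi\colon R\to A'\to E[[s]]$. The entries of $\xi(u)$ are polynomials in $\ell^n\mathcal O[s]$, and their values at $s=1$ are the entries of $\xi_2(u)$.

Now map $\varphi$ to $R$. We have $\xi(\varphi)=0$. By Lemma 2.4, the element $\varphi^*(\xi(u)/\ell^n)$ of $\mathcal O\langle s\rangle$ is zero. Evaluating at $s=1$ gives $\xi_2(\varphi)=0$. ∎

### 2.8. Proof of Theorem 2.1

The kernel $\mathfrak P$ of $\mathbb T\to A$ is prime. By Lemma 2.7 and lying over, some prime $\mathfrak p_2\supset\mathfrak P$ of $\mathbb T$ lies above the point $\rho_2$ of $R^{\rm ps}$. Since $\rho_2(\tau_i)=1$, (4) gives $y_i\in\mathfrak p_2$. By Lemma 2.6, $\mathcal M_{\mathfrak p_2}\neq0$.

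Suppose that $\rho_2$ is not modular. Its trace is not a sum of two characters, because it differs from $2$ on some product of commutators. So some $\varphi_0\in R^{\rm ps}$ vanishes at the finitely many automorphic points of level $\mathcal U$, but not at $\rho_2$. Put
$$h_N=\varphi_0\prod_i\Big(t(\phi_{i,N})^2-(1+\varepsilon(\phi_{i,N}))^2\Big).$$
An automorphic representation of level $\mathcal U_{0,N}$ either has level $\mathcal U$, or is an unramified twist of Steinberg at some $v_{i,N}$. Hence $h_N$ kills the torsion-free module $M_N/(y)M_N$.

The limit $h$ of the $h_N$ satisfies
$$h(\rho_2)=\varphi_0(\rho_2)\prod_i\big((\operatorname{tr}\rho_2(\sigma_i))^2-4\big)\neq0.$$
Thus $h\notin\mathfrak p_2$, while $h\mathcal M\subset(y)\mathcal M\subset\mathfrak p_2\mathcal M$. Nakayama's lemma gives $\mathcal M_{\mathfrak p_2}=0$, a contradiction. ∎

## 3. A pencil of modular points

Let $\bar r$ be as in Theorem C. We may replace $K$ by finite totally real extensions.

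We use Hilbert irreducibility in the following form [Se, §§3.5–3.6]. For a finite map from an integral curve to $\mathbb P^1_K$, suitable congruence conditions on $t$ force the fibre over $t$ to be a single reduced point. These conditions can be imposed at finitely many places outside any given finite set.

We also use a lemma that goes back to Rumely and Moret-Bailly [MB].

**Lemma 3.1.** *Let $X/K$ be a smooth projective geometrically connected curve, and let $D>0$ be a divisor. For finitely many places $w$, let $\Omega_w\subset(X\setminus D)(K_w)$ be nonempty and open. There is $f\in K(X)$ whose polar divisor is a positive multiple of $D$, and whose zeros are simple and, for each $w$, all lie in $\Omega_w$.*

*Proof.* Let $J$ be the Jacobian, and put $D'=(1+\dim J)D$. The map $\Omega_w^{\deg D'}\to J(K_w)$ sending $(x_i)$ to $\sum x_i-D'$ is a submersion on a nonempty open set $O$. Since $J(K_w)$ is compact, some nonempty finite sum of elements of the open image of $O$ is zero. So for all sufficiently divisible $m\geq3$ there are $m$ tuples in $O$ whose total divisor is linearly equivalent to $mD'$.

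Two coinciding points can be separated by moving one of them and compensating in a tuple containing neither. This gives the required function over each $K_w$, with $m$ independent of $w$. The conditions are open, so weak approximation in $H^0(X,mD')$ finishes the proof. ∎

### 3.1. Lifting to $\mathrm{GL}_2$

The image of $\bar r$ is a compact $\ell$-adic Lie group, so its Frattini subgroup is open and defines a finite cover of $U$. Apply Lemma 3.1 to the open sets of odd real points. Then apply Hilbert irreducibility to the composite of this cover with the resulting function, taking $t$ near $0$ at each real place. We obtain a totally real point $x_0$ of $U$, odd at every real place, whose Galois group has the same image as $\pi_1(U)$. Enlarge $K$ so that $x_0\in U(K)$.

For $E$ large enough, the group
$$\widetilde\Pi=\{(g,h)\in\pi_1(U)\times\mathrm{GL}_2(E):\ h\text{ lifts }\bar r(g),\ \det h=\varepsilon(g)\}$$
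is a central extension of $\pi_1(U)$ by $\pm1$. Its pullback by $x_0$ is a class in $\mathrm{Br}(K)[2]$. This class is trivial at the real places, because a nonscalar matrix with scalar square and determinant $-1$ has square $1$. So it splits over a totally real quadratic extension.

We may therefore write $\widetilde\Pi=\widetilde\Pi^{\rm geo}\rtimes G_K$. Choose a stable lattice, and let $\rho_0\colon G_K\to\mathrm{GL}_2(\mathcal O)$ be the resulting representation. Its image $\mathcal G$ is Zariski dense in $\mathrm{GL}_2$. Fix $n=n(\mathcal G)$ as in Theorem 2.1.

Let $\Delta$ be the kernel of $\widetilde\Pi^{\rm geo}\to\mathrm{GL}_2(\mathcal O/\ell^n)$. Then $\Delta\rtimes G_K$ maps isomorphically to an open subgroup of $\pi_1(U)$. It defines a geometrically connected cover with a rational point, carrying an $\mathcal O$-local system $T$ that lifts $\bar r$ and satisfies
$$\det T=\varepsilon,\qquad T/\ell^n\cong\text{the pullback of }\rho_0\bmod\ell^n.\tag{6}$$

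The local monodromies of $T$ are quasi-unipotent and trivial modulo $\ell^2$, hence unipotent. Fill in the cusps where they are trivial, and call the resulting affine curve $C_1$. As in [KL], we pass to a further cover to control quadratic twists. Let $C\to C_1$ be the maximal geometric abelian étale cover of exponent two, with the $K$-structure given by the rational point.

On both curves, the geometric monodromy of $T$ is Zariski dense in $\mathrm{SL}_2$, and every cusp has nontrivial unipotent monodromy. A dense open subset of $C$ is finite étale over $U$.

By [Pe, Proposition 6.1], $T$ extends to models $\mathcal C\to\mathcal C_1$ over $\mathcal O_{K,S_0}$, for a finite set $S_0$ containing the places above $2\ell$. We take these models to be complements of étale divisors in smooth proper curves, with $\mathcal C\to\mathcal C_1$ finite étale.

### 3.2. Special fibres

**Lemma 3.2.** *Let $f\colon C\to\mathbb A^1$ be finite, and let $v$ be any finite place of $K$. There is a nonempty open set $\Omega_v\subset K_v$ such that, for $t\in\Omega_v$, the stalk $T_x$ is special at every point $x$ of $f^{-1}(t)$.*

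*Proof.* Choose a finite extension $k/K_v$ containing all extensions of degree at most $\deg f$. All the points in question, and all cusps, are then $k$-rational.

We first claim that if $x_j\in C(k)$ and the $T_{x_j}$ converge to a special representation $\rho$, then $T_{x_j}$ is special for large $j$. For $v\nmid\ell$ this holds because finite subgroups of $\mathrm{GL}_2(\mathcal O)$ have bounded order.

Let $v\mid\ell$. By [Pe, Theorem 1], $T\otimes\psi$ is de Rham for some character $\psi$ of $G_k$. Its stalks all have the same labelled weights [LZ]. Their inertial types have traces in one finite extension of $\mathbb Q_\ell$, hence have bounded order. So they all become semistable over one finite extension $k'$ of $k$. The semistable representations of $G_{k'}$ with given weights form a closed set, and so do the crystalline ones [Ki].

It follows that $\rho\otimes\psi$ is de Rham with these weights. Hence $\psi$ is de Rham, and the $T_{x_j}$ are de Rham with the weights of $\rho$. Moreover $\rho\otimes\psi$ is not crystalline over $k'$, so neither is $T_{x_j}\otimes\psi$ for large $j$. This proves the claim.

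Each $T_x/\ell^e$ is locally constant in $x$. So the special locus in $C(k)$ is open, and it remains to find one suitable $t$.

Let $z$ be a parameter at a cusp. Over $k((z))$, the representation $T$ is a quadratic twist of an extension of $1$ by $\varepsilon$. Its Kummer class is $c+\nu[z]$, with $c\in H^1(k,\mathcal O(1))$ and $\nu\neq0$. Modulo $\ell^e$ this description holds on a punctured étale neighbourhood of the cusp, hence at all $k$-points close enough to it.

Let $\pi$ be a uniformizer of $K_v$. For large $m$, every $x\in f^{-1}(\pi^{-m})$ is near a cusp. The valuation of $c+\nu[z(x)]$ is then a nonconstant affine function of $m$, depending only on the cusp. Choose an integer $m_0$ at which none of these functions vanishes, and put $m_j=m_0+\ell^j$. Every limit of a subsequence of stalks $T_{x_j}$, with $f(x_j)=\pi^{-m_j}$, is special. By compactness and the claim, $t=\pi^{-m_j}$ works for large $j$. ∎

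### 3.3. An auxiliary abelian variety

We follow Taylor [Ta]. Choose a totally real field $M$ with distinct primes $\lambda$ and $\mathfrak r$ such that $M_\lambda\cong E$ and $M_{\mathfrak r}=\mathbb Q_3$. Fix a surjection $\bar\tau\colon G_{\mathbb Q}\to\mathrm{GL}_2(\mathbb F_3)$ with cyclotomic determinant.

Let $Y/K$ classify Hilbert–Blumenthal abelian varieties $B$ with multiplication by $\mathcal O_M$, with the polarization type of (elliptic curve)$\,\otimes\,\mathcal O_M$, together with symplectic isomorphisms
$$T_\lambda B/\ell^n\cong\rho_0\bmod\ell^n,\qquad B[\mathfrak r]\cong\bar\tau.$$
The variety $Y$ is smooth and geometrically connected. It has the following local points.

* It has points at each real place. On $(M\otimes\mathbb C)/(\mathcal O_M+\mathcal O_M(b/2+i))$, with $b\in\mathcal O_M$, complex conjugation has matrix $\left(\begin{smallmatrix}1&b\\0&-1\end{smallmatrix}\right)$. Every involution of determinant $-1$ over $\mathcal O$ or $\mathbb F_3$ has this shape in a basis of any prescribed determinant. Choose $b$ by the Chinese remainder theorem.
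* For almost all $w$, it has a $K_w$-point with good reduction, by Lang–Weil and Hensel's lemma.
* For every finite $v$, the potentially multiplicative locus in $Y(\overline K_v)$ is open and Galois stable. It is nonempty, since it contains (Tate curve)$\,\otimes\,\mathcal O_M$.

Now make the following choices, in order.

**(a)** Choose a finite set $W$ of finite places outside $S_0$, unramified for $\rho_0$, at which $\mathcal C(\mathcal O_w)\neq\emptyset$ and $Y$ has a point with good reduction. Choose it so that its Frobenius elements meet every conjugacy class of $\mathcal G\bmod\ell^n$. Let $\mathcal F$ be the maximal totally real extension of $K$ in which $W$ splits completely. For every finite $F/K$ inside $\mathcal F$, the groups $\rho_0(G_F)$ and $\mathcal G$ agree modulo $\ell^n$.

**(b)** By Lemma 3.1, choose a finite map $f\colon C\to\mathbb A^1$, of degree $d$ say, whose zeros are simple, are totally real, and lie in $\mathcal C(\mathcal O_w)$ for $w\in W$. Choose a finite set $S_1\supset S_0$, disjoint from $W$, such that $f$ extends to a finite map on $\mathcal C$ away from $S_1\cup W$. Choose a rational prime $p_0$ lying below no place of $S_1\cup W$.

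**(c)** By Moret-Bailly's theorem ([MB]; see [BLGGT, Proposition 3.1.1]), $Y$ has a point $B$ over a finite extension of $K$ inside $\mathcal F$, with good reduction above $W$ and potentially multiplicative reduction above $S_1$ and $p_0$. After a further extension inside $\mathcal F$, it is semistable. Replace $K$ by this field, and each set of places by its preimage.

Let $\Sigma$ be the set of bad places of $B$. It contains $S_1$ and the places above $p_0$, and it is disjoint from $W$. At these places the reduction is purely toric, so $T_\lambda B$ is special.

The representation $T_\lambda B$ is modular over *every* totally real finite extension $F$ of $K$. Indeed, the conjugates of complex conjugation generate $\mathrm{GL}_2(\mathbb F_3)$, so $\bar\tau|_{G_F}$ is still surjective. It is modular by Langlands–Tunnell, and it is absolutely irreducible over $F(\zeta_3)$. Under these conditions, every lift that is unramified almost everywhere, has determinant $\varepsilon$, and is potentially semistable of weight two above $3$ is modular ([BD, Théorème 3.2.2], used as in [FLS, Theorems 2 and 3]). So $T_{\mathfrak r}B$ is modular over $F$, and hence so is $T_\lambda B$.

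### 3.4. Good parameters

Call $t\in K$ *good* if the following hold.

* The fibre $f^{-1}(t)$ is a single reduced point $x$, and its residue field $F_t$ embeds in $\mathcal F$ over $K$.
* For every finite extension $F/F_t$ that embeds in $\mathcal F$ over $K$, the representation $T_x|_{G_F}$ is modular, special above $\Sigma$, and unramified at the other finite places.

Fix a $\mathbb Z$-basis of $\mathcal O_K$, and let $\|u\|$ be the largest absolute value of a coordinate of $u$.

**Proposition 3.3.** *There are $t_0\in K$, a positive integer $N_0$ and a constant $c_0$ such that*
$$t=t_0+N_0(1+p_0u)\,p_0^{-k}\tag{7}$$
*is good whenever $u\in\mathcal O_K$ and $p_0^k\geq c_0(1+\|u\|)$.*

*Proof.* Impose the following conditions on $t$.

* At the real places and at $W$, $t$ is close to $0$.
* At $v\in\Sigma$ not above $p_0$, $t$ lies in the set of Lemma 3.2.
* At $v\mid p_0$, $|t|_v>1$.
* Elsewhere $t$ is integral, and it satisfies finitely many congruences that force $f^{-1}(t)$ to be a single reduced point.

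By strong approximation, some $t_0$ satisfies the conditions at all places not above $p_0$. For a suitable $N_0$ prime to $p_0$, and for large $c_0$, the elements (7) then satisfy all the conditions.

For such $t$, the field $F_t$ embeds in $\mathcal F$. Away from $\Sigma$ the point $x$ is integral on $\mathcal C$, so $T_x$ is unramified. Above $p_0$ it reduces to a cusp, so $T_x$ has infinite inertia by Abhyankar's lemma. Thus $T_x$ is special at every place above $\Sigma$. By (6) and (a), Theorem 2.1 applies over $F$, with $\rho_1=T_\lambda B$ and $\rho_2=T_x$. ∎

## 4. The sieve

Choose a finite set $S\supset\Sigma\cup W$ of finite places such that $t_0$ is $S$-integral and $N_0$ is an $S$-unit. Enlarge it so that the finite flat map $f\colon\mathcal C\to\mathbb A^1$ over $\mathcal O_{K,S}$ is étale away from the zeros of a monic polynomial $\mathfrak d\in\mathcal O_{K,S}[t]$. All primes $\mathfrak p,\mathfrak q$ below lie outside $S$.

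Fix an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$, and let $\sigma\in\operatorname{Aut}(\mathbb C)$. **Implied constants never depend on $\sigma$.**

### 4.1. The vertical fibres

Let $T_{\mathfrak q}$ be the restriction of $T$ to the fibre $\mathcal C_{1,\mathfrak q}$, or its pullback to $\mathcal C_{\mathfrak q}$. By specialization of tame fundamental groups, it has the same geometric and local monodromy as $T$. Let $a(y)$ be its Frobenius trace at a point $y$ over a finite field with $Ny$ elements.

We use the theorems of Drinfeld and Lafforgue [La, VII.5–VII.6]. The sheaf $T_{\mathfrak q}$ is pure, and its traces generate a number field. It has a pure irreducible companion $T_{\mathfrak q}^\sigma$ with traces $\sigma a(y)$, whose Weil–Deligne representations at the cusps are the $\sigma$-conjugates of those of $T_{\mathfrak q}$. In particular, $T^\sigma_{\mathfrak q}$ has nontrivial unipotent local monodromy, so it is tame and has geometric monodromy group $\mathrm{SL}_2$. Put
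$$\hat a(y)=\frac{a(y)}{\sqrt{Ny}},\qquad \hat a^\sigma(y)=\frac{\sigma a(y)}{\sqrt{Ny}}.$$
Both lie in $[-2,2]$.

Call $\mathfrak q$ *stable* for $\sigma$ if $T^\sigma_{\mathfrak q}\cong T_{\mathfrak q}\otimes s(\mathfrak q)^{\deg}$ on $\mathcal C_{\mathfrak q}$, for some sign $s(\mathfrak q)$. We will twice use the following fact, which holds because $\mathrm{PGL}_2$ has trivial centre.

(†) Two homomorphisms to $\mathrm{PGL}_2$ that agree on a normal subgroup with Zariski dense image are equal.

Suppose that the adjoint sheaves of $T_{\mathfrak q}$ and $T^\sigma_{\mathfrak q}$ are geometrically isomorphic on $\mathcal C_{\mathfrak q}$. By (†), the two sheaves differ on $\mathcal C_{1,\mathfrak q}$ by a character, whose square is trivial. By the construction of $C$, this character is geometrically trivial on $\mathcal C_{\mathfrak q}$. So $\mathfrak q$ is stable.

For a tame sheaf on $\mathcal C_{\mathfrak q}$, pure of weight zero and without geometric invariants, Deligne's Riemann hypothesis bounds the sum of the traces over $\mathcal C(k_{\mathfrak q})$ by $O(\operatorname{rank}\cdot N\mathfrak q^{1/2})$. This has three consequences, in which $y$ runs over $\mathcal C(k_{\mathfrak q})$.

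**(E1)** We have $\sum_y\hat a(y)^2=N\mathfrak q+O(N\mathfrak q^{1/2})$.

**(E2)** If $\mathfrak q$ is not stable, then $\sum_y(\hat a(y)^2-\hat a^\sigma(y)^2)^2=2N\mathfrak q+O(N\mathfrak q^{1/2})$.

**(E3)** The function $\hat a$ takes $\gg N\mathfrak q^{1/6}$ distinct values when $N\mathfrak q$ is large. Indeed, the normalized traces on $\operatorname{Sym}^jT_{\mathfrak q}$, for $0\le j<R$, are polynomials in $\hat a$. Their Gram matrix, divided by $N\mathfrak q$, has entries $\delta_{ij}+O(R^2N\mathfrak q^{-1/2})$. So they are linearly independent when $R^3N\mathfrak q^{-1/2}$ is small.

### 4.2. Propagation of stability

**Proposition 4.1.** *There is $Q_0$ such that, for every $\sigma$, if all primes of norm at most $Q_0$ are stable, then all primes are stable.*

*Proof.* Let $\mathfrak p$ be an unstable prime of least norm $Q$. We assume that $Q$ is large and derive a contradiction.

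For $S$-integral $t$, put
$$c_t(\mathfrak q)=\sum_{y\in\mathcal C(k_{\mathfrak q}),\ f(y)\equiv t}\hat a(y)\,\hat a^\sigma(y)\ \in[-4d,4d].$$
Extend $c_t$ multiplicatively to squarefree ideals $\mathfrak n$ prime to $S$.

*Step 1: choice of points.* By (E2), there is $y_*\in\mathcal C(k_{\mathfrak p})$ with
$$\mathfrak d(f(y_*))\neq0,\qquad \hat a(y_*)^2\neq\hat a^\sigma(y_*)^2.$$
Choose a prime $\mathfrak q_0$ with norm in $[Q/2,Q)$, and put $R=\lfloor Q^{1/7}\rfloor$. By (E3), there are $y_1,\dots,y_R\in\mathcal C(k_{\mathfrak q_0})$ with distinct values $\hat a(y_j)$.

Put $m=N\mathfrak p\cdot N\mathfrak q_0$. Let $\mathcal Q$ be the set of primes not dividing $m$ with norm in $[Q/2,Q)$. Then $|\mathcal Q|\asymp Q/\log Q$. Every $\mathfrak q\in\mathcal Q$ is stable, so $s(\mathfrak q)c_t(\mathfrak q)\geq0$ for all $t$. By (E1), the average of $s(\mathfrak q)c_t(\mathfrak q)$ over $t\bmod\mathfrak q$ is $1+O(Q^{-1/2})$.

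Fix the least $k$ for which Proposition 3.3 applies to all $u$ with $\|u\|\le Q^4$. For each $j$, choose $u_j$ with coordinates in $[0,m)$ such that the corresponding parameter (7) satisfies
$$t\equiv f(y_*)\pmod{\mathfrak p},\qquad t\equiv f(y_j)\pmod{\mathfrak q_0}.\tag{8}$$
Let $u=u_j+mu'$, where the coordinates of $u'$ range over $[0,Q^2)$. The resulting parameters satisfy (8). They are equidistributed modulo each $\mathfrak q\in\mathcal Q$, with relative error $O(1/Q)$. By averaging, one of them, say $t_j$, satisfies
$$\sum_{\mathfrak q\in\mathcal Q}s(\mathfrak q)c_{t_j}(\mathfrak q)\geq\tfrac12|\mathcal Q|.\tag{9}$$
Each $t_j$ is good and has height $Q^{O(1)}$. Write $x_j$, $F_j$ and $c_j$ for the associated point, field and function.

*Step 2: forms on $\mathrm{GL}_4$.* Let $F/F_j$ be a finite extension that embeds in $\mathcal F$. Let $\pi_{j,F}$ be the unitary cuspidal representation attached to $T_{x_j}|_{G_F}$, and let $\pi^\sigma_{j,F}$ be that of the $\sigma$-conjugate Hilbert eigenform. Both are quadratic twists of Steinberg above $\Sigma$, so neither is dihedral. Both are unramified at the other finite places, and tempered [Bl].

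They are not twists of one another. Otherwise, by (†), their projective Galois representations, which have Zariski dense image, would already agree over $F_j$. But by (8), $F_j$ has a place of degree one over $\mathfrak p$ at which $x_j$ reduces to $y_*$, and $\hat a(y_*)^2\neq\hat a^\sigma(y_*)^2$.

By Ramakrishnan's theorem and cuspidality criterion [Ra, Theorem M],
$$\Pi_{j,F}=\pi_{j,F}\boxtimes\pi^\sigma_{j,F}$$
is a cuspidal automorphic representation of $\mathrm{GL}_4(\mathbb A_F)$. It is self-dual, with trivial central character.

Every field factor $F$ of $F_i\otimes_KF_j$ embeds in $\mathcal F$. Write $i\sim j$ if $\Pi_{i,F}\cong\Pi_{j,F}$ for some such $F$. We claim that, for each $j$,
$$\#\{i:i\sim j\}=O(1).\tag{10}$$
Suppose that $\Pi_{i,F}\cong\Pi_{j,F}$. By (8), there is a place $w$ of $F$ at which $x_i$ reduces to $y_i$. Let $e\le d^2$ be its degree over $\mathfrak q_0$. The Satake parameter of $\Pi_{j,F}$ at $w$ is determined by $e$ and by the reduction of $x_j$, which is one of at most $d$ closed points. So it is one of at most $d^3$ multisets depending only on $j$. Write $\hat a(y_i)=\alpha+\alpha^{-1}$. Then $\alpha^{2e}$ is a product of two members of that multiset. This leaves $O(1)$ possibilities for $\hat a(y_i)$, and hence for $i$.

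*Step 3: near orthogonality.* Suppose that $i\not\sim j$. Put
$$L_{ij}(z)=\prod_FL(z,\Pi_{i,F}\times\Pi_{j,F}),$$
the product being over the field factors of $F_i\otimes_KF_j$. By Rankin–Selberg theory, $L_{ij}$ is entire of finite order and satisfies the usual functional equation.

Each $F$ has bounded degree. It is unramified over $K$ outside $S$ and the primes dividing $\mathfrak d(t_i)\mathfrak d(t_j)$, a nonzero number of height $Q^{O(1)}$. So its discriminant is $Q^{O(1)}$. There are only finitely many possibilities for the local components above $\Sigma$ and $\infty$. Hence the analytic conductor of $L_{ij}$ is $Q^{O(1)}$. The convexity bound [IK, Chapter 5] gives
$$|L_{ij}(z)|\ll\big(Q(1+|z|)\big)^{O(1)}\qquad(3/4\le\operatorname{Re}z\le2).$$

If $\mathfrak q\nmid\mathfrak d(t_i)\mathfrak d(t_j)$, the places of $F_i\otimes_KF_j$ of degree one over $\mathfrak q$ correspond to pairs of $k_{\mathfrak q}$-points above $t_i$ and $t_j$. So the linear coefficient of the Euler factor of $L_{ij}$ at $\mathfrak q$ is $c_i(\mathfrak q)c_j(\mathfrak q)$. Write
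$$\sum_{\mathfrak n}c_i(\mathfrak n)c_j(\mathfrak n)N\mathfrak n^{-z}=L_{ij}(z)H_{ij}(z).$$
By temperedness, on $\operatorname{Re}z\geq3/4$ the Euler factors of $H_{ij}$ at these primes are $1+O(N\mathfrak q^{-3/2})$. The other $O(\log Q)$ factors are holomorphic and bounded there. Thus $H_{ij}$ is holomorphic and bounded by $Q^{O(1)}$ on that half-plane.

Mellin inversion, with the contour moved to $\operatorname{Re}z=3/4$, now gives
$$\sum_{\mathfrak n}c_i(\mathfrak n)c_j(\mathfrak n)e^{-N\mathfrak n/X}\ll Q^{A}X^{3/4}\qquad(i\not\sim j),\tag{11}$$
for a fixed positive integer $A$ independent of $X$. For arbitrary $i,j$, comparison with $\zeta_K(1+1/\log X)^{16d^2}$ bounds the same sum by $O(X(\log X)^{16d^2})$.

*Step 4: the contradiction.* Put $\kappa=4A+4$ and $X=Q^\kappa$, so that the right side of (11) is $X/Q$. Let $\mathcal N$ be the set of products of $\kappa$ distinct primes of $\mathcal Q$. Its members have norm at most $X$, and $|\mathcal N|\ll X$. Extend $s$ multiplicatively to $\mathcal N$.

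The terms of (9) lie in $[0,4d]$. Hence, for every $j$,
$$\sum_{\mathfrak n\in\mathcal N}s(\mathfrak n)c_j(\mathfrak n)\gg|\mathcal Q|^\kappa\gg\frac X{(\log Q)^\kappa}.$$
Sum over $j$, and apply Cauchy–Schwarz, (10) and (11):
$$
\frac{R^2X^2}{(\log Q)^{2\kappa}}
\ll X\sum_{\mathfrak n}\Big(\sum_{j=1}^Rc_j(\mathfrak n)\Big)^2e^{-N\mathfrak n/X}
\ll RX^2(\log Q)^{16d^2}+\frac{R^2X^2}{Q}.
$$
It follows that $R\ll(\log Q)^{2\kappa+16d^2}$. Since $R=\lfloor Q^{1/7}\rfloor$, this is false for large $Q$. ∎

## 5. Proofs of the main theorems

**Proof of Theorem C.** Let $E_0$ be the number field generated by the traces of the finitely many sheaves $T_{\mathfrak q}$ with $N\mathfrak q\le Q_0$. Let $\sigma\in\operatorname{Aut}(\mathbb C/E_0)$. By Proposition 4.1, every prime is stable for $\sigma$.

We remove the signs $s(\mathfrak q)$ using a cusp, in the spirit of [KL]. Let $K'/K$ be a finite extension, not necessarily totally real, over which some cusp of $C$ is rational. Let $\mathfrak q'$ be a prime of $K'$ of degree $e$ over $\mathfrak q$. At the reduction of this cusp, Frobenius acts on the inertia coinvariants of $T_{\mathfrak q}$ by $\pm1$, because the monodromy is unipotent and nontrivial and the determinant is $\varepsilon$. It therefore acts by the same sign for the companion. Hence $s(\mathfrak q)^e=1$.

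So $\sigma$ fixes the trace at every closed point of $\mathcal C\otimes\mathcal O_{K',S}$. As $\sigma$ was arbitrary, all these traces lie in $E_0$. Theorem 1.1 now applies to $T$ on $C_{K'}$. Restrict to the dense open subset that is finite étale over $U$. ∎

The remaining deductions use two observations. First, local monodromy is quasi-unipotent. So in Theorems A and B the geometric monodromy is irreducible and contains a nontrivial unipotent element, and its image in $\mathrm{PGL}_2$ is Zariski dense. Second, infinite monodromy at a $K$-rational cusp implies oddness. Indeed, complex conjugation at a nearby real point inverts the loop around the cusp, and this loop has infinite order in $\mathrm{PGL}_2$.

**Proof of Theorem A.** A $G_K$-invariant $\ell$-adic character of the geometric fundamental group has finite order, by weights. So a power of $\varepsilon\det L$ is a character of $G_K$. Continuous characters $G_K\to\overline{\mathbb Q}_\ell^\times$ have roots of every order, up to characters of finite order. We can therefore choose $\psi$ so that $\varepsilon\det(L\otimes\psi)$ has finite order. If $\varepsilon\det L$ already has finite order, take $\psi=1$.

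Theorem C gives a finite étale cover $p\colon U'\to U$, an abelian scheme $A'/U'$, and a summand $T$ of its Tate module. On $U'$, the local systems $L\otimes\psi$ and $T^\vee$ differ by a character, which has finite order by comparison of determinants. After enlarging $U'$ they are isomorphic.

Let $A=\operatorname{Res}_{U'/U}A'$. Its first cohomology is $p_*$ of that of $A'$. It therefore has $p_*p^*(L\otimes\psi)$, and hence $L\otimes\psi$, as a direct summand. ∎

**Proof of Theorem B.** (1) The geometric monodromy preserves a nondegenerate form, which is symmetric since the rank is odd. So it is Zariski dense in $\mathrm{SO}_3\cong\mathrm{PGL}_2$. The arithmetic monodromy lies in the normalizer $\mathrm{SO}_3\times\mu_3$ of this group in $\mathrm{SL}_3$.

By Theorem C, on some finite étale cover $p\colon U'\to U$ we have $L\cong\operatorname{Sym}^2(T^\vee)(1)$. This is a summand of $(\mathcal H\otimes\mathcal H)(1)$, where $\mathcal H$ is the first cohomology of an abelian scheme $A'/U'$. Now $p_*(\mathcal H\otimes\mathcal H)$ is a summand of $p_*\mathcal H\otimes p_*\mathcal H$. By Künneth, the square of $\operatorname{Res}_{U'/U}A'$ has the required property.

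(2) By Schur's lemma, the projectivization of $L$ extends uniquely to $\pi_1(U)$. The extension takes values in the normalizer in $\mathrm{PGL}_2(E)$ of the geometric monodromy, which is compact. It has closed graph, so it is continuous. Also $\det L$ has finite order, being $G_K$-invariant.

By Theorem C, on a finite étale cover of $U_{\overline K}$ the local system $L$ differs from a summand of $R^1$ of an abelian scheme by a character of finite order. Trivialize this character and take the Weil restriction as before. ∎
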